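\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{ppn}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bE}{\mathbf E}
\newcommand{\bM}{\mathbf M}
\newcommand{\g}{\mathfrak g}
\newcommand{\one}{\mathbf 1}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\cut}{cut}

\title{Inference in Ferromagnetic Ising Models at Every Temperature:\\ There Is No Latent Heat}
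\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
One sample from an Ising model can be far more informative about the temperature at a phase transition than elsewhere. In this paper, we prove a bound on this information that holds for every ferromagnetic model on $N$ spins and at every temperature, with no condition on the graph or the weights. Changing the inverse temperature by a relative amount $\delta$ moves the law by at most $CN\delta^{1+\kappa}$ in Kullback--Leibler divergence, where $C$ and $\kappa>0$ are absolute constants. Hence the Fisher information is polynomially smaller than $N^2$, the sufficient statistic concentrates exponentially, and every limiting log-partition function has a H\"older continuous derivative. In particular, no sequence of ferromagnets has a first-order transition in the temperature. This was known for amenable and for unimodular transitive graphs, and it fails if one coupling is allowed to be negative. The method also gives power-law upper bounds for the critical magnetization in three dimensions.
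\end{abstract}

\section{Introduction}

The Ising model describes a vector $\sigma\in S_N:=\{-1,1\}^N$ of binary observations on a network. Its ingredients are a known symmetric matrix $J_N$ with zero diagonal and an unknown inverse temperature $\beta>0$. Writing $H_N(\tau):=\tau'J_N\tau$, the model is
\begin{equation}\label{pmf}
\P_\beta(\sigma=\tau)=2^{-N}\exp\Big\{\frac12\beta H_N(\tau)-F_N(\beta)\Big\},\qquad \tau\in S_N,
\end{equation}
where $F_N$ is the log-partition function. It is called \emph{ferromagnetic} when the entries of $J_N$ are non-negative.

Chatterjee \cite{C} proved that, from one sample, the maximum pseudolikelihood estimate (MPLE) of $\beta$ is $\sqrt N$-consistent when $J_N$ has bounded operator norm and $F_N(\beta)$ is of order $N$. Bhattacharya and Mukherjee \cite{BM} obtained the rate $\sqrt{a_N}$ when $F_N$ has order $a_N$ around $\beta$. Their hypothesis leaves out the critical points at which this order changes. Later papers have removed side conditions \cite{DDDK} and found limit laws \cite{Deb}.

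These results bound the error of one estimator from above. What any estimator can achieve is decided by the curvature of $F_N$, since $F_N''(\beta)=\frac14\Var_\beta(H_N)$ is the Fisher information. When $F_N=O(N)$, convexity gives $F_N''=O(N)$ at most temperatures, but it says nothing about a given one. Critical points have therefore been studied one family at a time, for instance for dense regular graphs \cite{XM} and sparse random graphs \cite{PS}. On the square lattice the critical Fisher information has order $N\log N$ \cite{FF}, so $\sqrt N$ is not always the right scale.

The extreme possibility is a \emph{first-order transition}, or latent heat: a point where $F_N'/N$ jumps in the limit. There the Fisher information can reach $N^2$, and one sample separates temperatures at distance of order $1/N$. The sufficient statistic has no law of large numbers, and data simulated from the fitted model need not resemble the data it was fitted to. This kind of degeneracy is a familiar obstacle in exponential families for networks \cite{Sch}. It occurs in the Potts model with three colors \cite{EW}, and in Ising models with couplings of both signs \cite{Abi}. Can it occur in a ferromagnetic Ising model, on some graph and with some weights?

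The answer has been known for graphs with a transitive symmetry. On $\Z^d$, the absence of latent heat was completed by Bodineau \cite{Bod} and by Aizenman, Duminil-Copin and Sidoravicius \cite{ADS}. Raoufi \cite{R} proved it for all amenable transitive graphs, by an ergodic argument that gives no modulus of continuity. Hutchcroft \cite{H} proved H\"older continuity on nonamenable unimodular transitive graphs, by an argument that depends on nonamenability. Neither result applies to a general finite network.

In this paper, we show that the answer is no for all ferromagnets, with a polynomial rate and absolute constants (Theorem~\ref{main}). The sufficient statistic therefore concentrates at every temperature (Corollary~\ref{conc}). No test can resolve a relative change in temperature smaller than $N^{-22/23}$ (Corollary~\ref{test}), and every limit of $F_N/N$ is continuously differentiable (Corollary~\ref{limit}). To our knowledge, a H\"older bound on the energy is new even on $\Z^3$. On that lattice we also obtain power-law upper bounds for the critical magnetization (Theorem~\ref{cubic}).

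The proof uses random currents \cite{A}. The response of the energy to a field is the weight of two adjacent clusters that avoid each other, each carrying a source at the place where they touch. Aizenman, Kesten and Newman \cite{AKN} showed that two large percolation clusters rarely touch, and Hutchcroft \cite{H} adapted their argument to random currents. It applies at a typical edge, however, and an edge carrying sources is not typical. Our main observation is that two uses of the Cauchy--Schwarz inequality, each conditional on one of the clusters, remove the sources from that edge (Proposition~\ref{cs}). The step is in the spirit of Lawler's treatment of non-intersecting random walks \cite{Law}, and it needs no geometry. Very weak couplings require a separate mean-field argument, and very strong ones are contracted.

\subsection{Organization}
Section~\ref{results} states the main theorems and their statistical consequences, and Section~\ref{apps} applies them to particular graphs. Section~\ref{pfmain} reduces the theorems to three lemmas. The central one is proved in Section~\ref{pfstrong} and the other two in Appendix~\ref{app}. Section~\ref{pfapps} proves the corollaries and the result on $\Z^3$. Unless stated otherwise, $C$ and $c$ are positive absolute constants that may change from line to line.

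\section{Smoothness of the log-partition function}\label{results}

For $0<\delta\le\frac12$, put
\[
\Delta_N(\beta,\delta):=F_N(\beta+\beta\delta)+F_N(\beta-\beta\delta)-2F_N(\beta).
\]
This is the sum of the Kullback--Leibler divergences $D(\P_\beta\|\P_{\beta+\beta\delta})$ and $D(\P_\beta\|\P_{\beta-\beta\delta})$. At a first-order transition it has order $N\delta$.

\begin{thm}\label{main}
Let $\kappa:=1/22$. There is an absolute constant $C$ such that, for every $N$, every $J_N$ with non-negative entries, every $\beta>0$ and every $0<\delta\le\frac12$,
\[
\Delta_N(\beta,\delta)\le CN\delta^{1+\kappa}.
\]
\end{thm}

The exponent improves when there are no very weak couplings.

\begin{thm}\label{sparse}
Let $J_N$ have non-negative entries and let $0<\eps\le1$. Suppose that $\beta J_N(i,j)\ge\eps$ whenever $J_N(i,j)\ne0$. Then, for $0<\delta\le\frac12$,
\[
\Delta_N(\beta,\delta)\le C\eps^{-1/9}\delta^{10/9}\sum_{i<j}\beta J_N(i,j).
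\]
\end{thm}

In the next three corollaries, $J_N$ is an arbitrary interaction matrix with non-negative entries.

\begin{cor}\label{conc}
For every $\beta>0$, the following hold.
\begin{enumerate}
\item[(a)] The Fisher information satisfies $\beta^2F_N''(\beta)\le CN^{44/23}$.
\item[(b)] For $0\le t\le1$, $\P_\beta\big(\beta|H_N-\E_\beta H_N|\ge 2tN\big)\le2\exp(-cNt^{23})$.
\item[(c)] For $0<\delta\le\frac14$, $0\le\beta\{F_N'(\beta+\beta\delta)-F_N'(\beta-\beta\delta)\}\le CN\delta^{\kappa}$.
\end{enumerate}
\end{cor}

The maximum likelihood estimate $\hat\beta$, when it is positive and finite, matches the mean of $H_N$ to the observed value. By part (a), a sample from the fitted model reproduces that value up to an error of order $N^{22/23}/\hat\beta$. This holds for every data set, so the degeneracy described in the introduction cannot arise.

\begin{cor}\label{test}
Let $\beta>0$ and $0<\delta\le\frac14$.
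\begin{enumerate}
\item[(a)] Let $\tilde\P_\beta$ be the model \eqref{pmf} with a matrix $\tilde J_N$ such that $|\tilde J_N-J_N|\le\delta J_N$ entrywise. Then
\[
D(\P_\beta\|\tilde\P_\beta)+D(\tilde\P_\beta\|\P_\beta)\le CN\delta^{1+\kappa}.
\]
\item[(b)] If $\delta=o(N^{-22/23})$, then for every test of $\beta$ against $\beta+\beta\delta$ the power minus the size tends to $0$.
\item[(c)] If $\delta=cN^{-22/23}$ with $c$ small enough, then every estimator has error at least $\beta\delta/2$ with probability at least $1/3$ under one of $\P_\beta$ and $\P_{\beta+\beta\delta}$.
\end{enumerate}
\end{cor}

\begin{cor}\label{limit}
Suppose $F_N/N$ converges pointwise to a finite function $F$ on an open interval $I\subset(0,\infty)$. Then $F$ is differentiable on $I$, and $F'$ is locally H\"older continuous with exponent $\kappa$. Moreover, $H_N(\sigma)/(2N)\to F'(\beta)$ in $\P_\beta$-probability for every $\beta\in I$.
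\end{cor}

\begin{remark}
Non-negative external fields that scale with $\beta$ are included, since they are couplings to one additional spin. We do not expect the exponents to be optimal, and we do not determine the exact rate of estimation at a general critical point. The square lattice shows that Theorem~\ref{main} is false with $\kappa=1$.
\end{remark}

\section{Applications}\label{apps}

We first show that the sign condition is needed on every edge. The example is a version of the star network of \cite{Abi}.

\begin{example}
Take $n$ leaves and two hubs, so that $N=n+2$. Join each hub to each leaf with coupling $1$, and join the hubs with coupling $-n/2$. Then
\[
2e^{F_N(\beta)}=e^{-\beta n/2}\cosh^n(2\beta)+e^{\beta n/2}.
\]
The strictly convex function $\log\cosh(2\beta)-\beta$ has a simple zero $\beta_*>0$, at which the two terms exchange dominance. So $\lim F_N/N$ has a corner at $\beta_*$, and $F_N''(\beta_*)$ has order $N^2$.
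\end{example}

\subsection{Graphs of bounded average degree}

\begin{cor}\label{graphs}
Let $J_N$ be the adjacency matrix of a graph with at most $dN$ edges. Then $\Delta_N(\beta,\delta)\le C'N\delta^{10/9}$ and $F_N''(\beta)\le C'N^{9/5}$, where $C'$ depends only on $d$ and, locally uniformly, on $\beta$. No estimator has error $o_P(N^{-9/10})$ uniformly in a neighborhood of $\beta$.
\end{cor}

If the degrees are bounded and there are at least $cN$ edges, the MPLE is $\sqrt N$-consistent \cite{C}. The optimal rate then lies between $N^{1/2}$ and $N^{9/10}$ at every temperature. For boxes in $\Z^d$, Corollary~\ref{graphs} shows that the energy density is locally H\"older continuous in $\beta$ with exponent $1/9$. Thus the specific heat exponent is at most $8/9$ in every dimension.

\subsection{Regular, random and dense graphs}

Bhattacharya and Mukherjee showed that the rate of the MPLE changes at the critical point for regular graphs, Erd\H os--R\'enyi graphs and convergent dense graphs. In \cite[Remark 3.2]{BM} they associate this change with a failure of differentiability of the limiting log-partition function. Corollary~\ref{limit} shows that the first derivative is continuous in all three cases, so the singularity is of higher order. Lemma 5.1 of \cite{BM} gives the order of $H_N(\sigma)$ away from critical points. On the scale $N$, Corollary~\ref{conc} sharpens this to a law of large numbers that includes them.

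\subsection{The cubic lattice}

Consider the nearest-neighbor model on $\Z^3$, with critical point $\beta_c$. Let $m(\beta,h)$ be its magnetization in a field $h>0$, and let $m^*(\beta):=m(\beta,0+)$. Let $\langle\cdot\rangle^+_{\Lambda_n}$ be the model at $\beta_c$ in $\Lambda_n:=[-n,n]^3$ with plus boundary condition. It is proved in \cite{ADS} that $m^*(\beta_c)=0$, without a rate. Power laws are classical in dimensions four and higher \cite{AF}. We know of no earlier power-law upper bound in dimension three.

\begin{thm}\label{cubic}
For all $h>0$, $\beta>\beta_c$ and $n\ge1$,
\[
m(\beta_c,h)\le Ch^{1/56},\qquad m^*(\beta)\le C(\beta-\beta_c)^{1/56},\qquad\langle\sigma_0\rangle^+_{\Lambda_n}\le Cn^{-1/57}.
\]
\end{thm}

\section{Proofs of Theorems \ref{main} and \ref{sparse}}\label{pfmain}

We absorb $\beta$ into the couplings. A \emph{ferromagnet} is a finite graph $(V,E)$ with $|V|=N$ and couplings $J_e\ge0$. It gives $\sigma$ the weight $\exp(\sum_eJ_e\sigma_e)$, where $\sigma_e:=\sigma_x\sigma_y$ for $e=xy$. Put $W:=\sum_eJ_e$. For $\cE\subset E$, let $f_\cE(t)$ be the log-partition function after the couplings on $\cE$ are multiplied by $1+t$, and let
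\[
D_\cE(\delta):=f_\cE(\delta)+f_\cE(-\delta)-2f_\cE(0).
\]
Then $D_E(\delta)=\Delta_N(\beta,\delta)$. By convexity, $D_\cE(\delta)/\delta$ is non-decreasing in $\delta$, and it is at most $2W$.

We write $\langle\cdot\rangle$ for expectations, and separate the arguments of a cumulant by semicolons. For ferromagnets with non-negative fields we use three classical facts (see \cite{FV,GHS}).
\begin{itemize}
\item \emph{Griffiths:} $\langle\sigma_A\rangle\ge0$ and $\langle\sigma_A;\sigma_B\rangle\ge0$, where $\sigma_A:=\prod_{x\in A}\sigma_x$. So correlations increase with the couplings and the fields.
\item \emph{FKG:} non-decreasing functions of $\sigma$ have non-negative covariance.
\item \emph{GHS:} $\langle\sigma_x;\sigma_y;\sigma_z\rangle\le0$.
\end{itemize}

\subsection{Technical lemmas}

The first lemma handles couplings that are bounded below. It is proved in Section~\ref{pfstrong}.

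\begin{lem}\label{strong}
Let $0<\eps\le1$, and suppose $J_e\ge\eps$ for all $e\in\cE$. Then $D_\cE(\delta)\le CW\delta(\delta/\eps)^{1/9}$ for $0<\delta\le\frac12$.
\end{lem}

The second handles small couplings. The third removes any dependence on the total coupling. Both are proved in Appendix~\ref{app}.

\begin{lem}\label{weak}
Suppose $J_e\le\eps$ for all $e\in\cE$. If $0<\delta\le\eps^{5/12}\le\frac12$, then $D_\cE(\delta)\le C(N+W)\delta\eps^{1/12}$.
\end{lem}

\begin{lem}\label{contract}
For every ferromagnet and every $\lambda>0$, there is a ferromagnet with at most $N$ vertices, total coupling at most $\lambda N$, and second difference $\tilde D$, such that $D_E(\delta)\le\tilde D(\delta)+2Ne^{-\lambda}$ for $0<\delta\le\frac12$.
\end{lem}

In Lemmas \ref{strong} and \ref{weak}, the couplings outside $\cE$ are arbitrary non-negative numbers.

\subsection{Completing the proofs}

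Theorem~\ref{sparse} is Lemma~\ref{strong} with $\cE$ the set of edges of positive coupling.

For Theorem~\ref{main}, put $\eps:=\delta^{4/7}$ and $\cE:=\{e:J_e\ge\eps\}$. The log-partition function is jointly convex in the couplings, so
\[
D_E(\delta)\le\tfrac12D_\cE(2\delta)+\tfrac12D_{E\setminus\cE}(2\delta).
\]
If $\delta$ is below an absolute constant, then $2\delta\le\eps^{5/12}\le\frac12$. Also $(\delta/\eps)^{1/9}=\eps^{1/12}=\delta^{1/21}$. Lemmas \ref{strong} and \ref{weak} now give
\begin{equation}\label{withW}
D_E(\delta)\le C(N+W)\delta^{22/21}.
\end{equation}
For the remaining $\delta\le\frac12$, \eqref{withW} follows from $D_E(\delta)\le2W\delta$. Apply \eqref{withW} to the ferromagnet given by Lemma~\ref{contract} with $\lambda=2\log(1/\delta)$. This yields
\[
D_E(\delta)\le CN\delta^{22/21}\log(1/\delta)+2N\delta^2\le CN\delta^{23/22},
\]
which proves the theorem. \qed

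\section{Proof of Lemma \ref{strong}}\label{pfstrong}

Fix numbers $K_e\ge\eps$ for $e\in\cE$, and put $K_e=0$ for $e\notin\cE$. In this section the couplings satisfy $J_e\ge K_e/2$ for all $e$. Define
\[
d_x:=\sum_yK_{xy},\qquad W_K:=\sum_eK_e,\qquad H_K:=\sum_eK_e\sigma_e,\qquad M:=\sum_xd_x\sigma_x.
\]
Sums over $(x,y)$ run over ordered pairs, so $\sum_{(x,y)}K_{xy}=\sum_xd_x=2W_K$. We add the field $hd_x$ at each vertex $x$, where $h>0$, and $\langle\cdot\rangle$ refers to this model.

\subsection{Random currents}

We recall the representation of \cite{GHS,A}. Add a vertex $\g$ with $\sigma_\g=1$, joined to each $x$ by a \emph{ghost edge} of coupling $hd_x$. A current $n$ assigns a non-negative integer to each edge. Its weight is $w(n):=\prod_eJ_e^{n_e}/n_e!$, and its set of sources $\partial n$ consists of the vertices of odd total degree. With $Z:=\sum_{\partial n=\emptyset}w(n)$, put
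\[
\bZ^{A,B}[\Psi]:=Z^{-2}\sum_{\partial n_1=A,\ \partial n_2=B}w(n_1)w(n_2)\Psi(n_1,n_2).
\]
This measure has total mass $\langle\sigma_A\rangle\langle\sigma_B\rangle$. We write $\bE$ for the expectation $\bZ^{\emptyset,\emptyset}$. As a set of sources, $xy$ means $\{x\}\triangle\{y\}$. Clusters and the relation $\lr$ refer to the edges on which $n_1+n_2>0$, and $\Gamma$ is the cluster of $\g$. The \emph{switching lemma} states that, for functions $\Psi$ of $n_1+n_2$,
\begin{equation}\label{switch}
\bZ^{A,xy}[\Psi]=\bZ^{A\triangle xy,\emptyset}[\Psi\,\one\{x\lr y\}].
\end{equation}
In particular,
\begin{equation}\label{basic}
\bE[\one\{x\lr\g\}]=\langle\sigma_x\rangle^2,\qquad\langle\sigma_A;\sigma_a\rangle=\bZ^{A\triangle a\g,\emptyset}[a\nlr\g],
\end{equation}
where $\g$ is added to $A$ if $|A|$ is odd.

Let $m_S(x)$ and $G_S(x,y)$ be the magnetization and the two-point function of the model from which the vertices of $S$ have been deleted. They are $0$ if an argument lies in $S$. Deleting $\g$ removes the field. If the cluster of a given vertex equals $S$, then all edges leaving $S$ are empty and the weights factorize. This has two consequences.
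\begin{itemize}
\item[(F1)] If all sources lie in $S$, the currents outside $S$ are two independent sourceless currents of the deleted model.
\item[(F2)] Giving one such current the sources $xy$ outside $S$ multiplies the weight by $G_S(x,y)$. When $y=\g$ this factor is $m_S(x)$.
\end{itemize}
Finally, define
\[
\chi(y):=\sum_ad_a\langle\sigma_y;\sigma_a\rangle,\qquad\chi_\Gamma(y):=\sum_ad_aG_\Gamma(y,a),\qquad R(x,y):=\bE\big[\one\{x\in\Gamma\}\chi_\Gamma(y)^2\big].
\]

\subsection{Removing the sources}

\begin{ppn}\label{cs}
For all distinct $x,y\in V$, the following hold.
\begin{enumerate}
\item[(a)] $\chi(y)\le h^{-1}$ and $\bE[\chi_\Gamma(y)^2]\le h^{-2}$.
\item[(b)] $\partial_h\langle\sigma_x\sigma_y\rangle\le h^{-1/2}\big(R(x,y)^{1/4}+R(y,x)^{1/4}\big)$.
\end{enumerate}
\end{ppn}

\begin{proof}
(a) By GHS, $\langle\sigma_y\rangle$ is concave in $h$. Hence $h\chi(y)\le\langle\sigma_y\rangle\le1$. Next, (F2) gives
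\[
h^2\,\bE[\chi_\Gamma(y)^2]=\sum_{a,b}(hd_a)(hd_b)\,\bZ^{ya,yb}[y\nlr\g].
\]
On the event $y\nlr\g$, the ghost edges at $a$ and $b$ are empty. Put one unit of $n_1$ on $a\g$ and one unit of $n_2$ on $b\g$. This multiplies the weight by $(hd_a)(hd_b)$, and both source sets become $y\g$. The map is injective, because the added units are the only ghost currents at the cluster of $y$ within $V$. The sum is therefore at most $\langle\sigma_y\rangle^2\le1$.

(b) By \eqref{basic},
\[
\partial_h\langle\sigma_x\sigma_y\rangle=\sum_ad_a\,\bZ^{xy\triangle a\g,\emptyset}[a\nlr\g].
\]
The cluster of $a$ has an even number of sources, so on this event it contains exactly one of $x$ and $y$. Let $T(x,y)$ be the contribution in which it contains $y$, and call the cluster $S$. By (F2),
\[
T(x,y)=\sum_ad_a\,\bZ^{ya,\emptyset}\big[\one\{y\nlr\g\}\,m_S(x)\big].
\]
The measure $\sum_ad_a\bZ^{ya,\emptyset}[\,\cdot\ \one\{y\nlr\g\}]$ has mass $\chi(y)$. The Cauchy--Schwarz inequality gives the first line below. The second follows from (F1) and \eqref{basic}, and the third from (F2) applied to $\Gamma$:
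\begin{align*}
T(x,y)^2&\le\chi(y)\sum_ad_a\,\bZ^{ya,\emptyset}\big[\one\{y\nlr\g\}\,m_S(x)^2\big]\\
&=\chi(y)\sum_ad_a\,\bZ^{ya,\emptyset}[y\nlr\g,\ x\lr\g]\\
&=\chi(y)\,\bE\big[\one\{x\in\Gamma\}\chi_\Gamma(y)\big].
\end{align*}
By Cauchy--Schwarz again, the last expectation is at most $R(x,y)^{1/2}$. With part (a), this gives $T(x,y)\le h^{-1/2}R(x,y)^{1/4}$. The other contribution is $T(y,x)$.
\end{proof}

\subsection{Two clusters rarely touch}

By the switching lemma, $R(x,y)$ is the weight of configurations whose sources are no longer tied to the edge $xy$. The martingale argument of \cite{AKN,H} can now be applied.

\begin{ppn}\label{akn}
If $0<h\le\eps\le1$, then $\sum_{(x,y)}K_{xy}R(x,y)\le CW_K\,\eps^{-1/2}h^{-3/2}$.
\end{ppn}

\begin{proof}
Consider the finite measure $\bM:=\sum_{a,b}d_ad_b\,\bZ^{ab,\emptyset}$ on $(a,b,n_1,n_2)$. Let $S$ be the cluster of $a$, which contains $b$, and let $\cA:=\{a\nlr\g\}$. By (F2) and \eqref{switch},
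\[
\bE\big[\one\{x\in\Gamma\}G_\Gamma(y,a)G_\Gamma(y,b)\big]=\bZ^{ya,yb}[x\in\Gamma,\ y\notin\Gamma]=\bZ^{ab,\emptyset}[\cA,\ x\in\Gamma,\ y\in S].
\]
The same identity holds without the condition on $x$. Put $K(S,\Gamma):=\sum_{y\in S,\,x\in\Gamma}K_{xy}$ and $d(S):=\sum_{y\in S}d_y$. Summing, and using Proposition~\ref{cs}(a), we get
\begin{equation}\label{two}
\sum_{(x,y)}K_{xy}R(x,y)=\bM[K(S,\Gamma)\one_\cA],\qquad\bM[d(S)\one_\cA]\le2W_K/h^2.
\end{equation}

\emph{Independent edges.} Let $\omega$ consist of the edges on which $n_1$ or $n_2$ is odd, together with the non-empty edges outside $\cE$. Ghost edges count as outside $\cE$. Given the parities of both currents, the edges are independent. An edge that is even in both is non-empty with probability $p_e:=1-\cosh^{-2}J_e=\tanh^2J_e$. We may therefore represent the set of non-empty edges as $\omega\cup\{e\in\cE:B_e=1\}$, where the $B_e$ are independent Bernoulli$(p_e)$ variables, independent of $(a,b,\omega)$.

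Let $\cA_0\supset\cA$ be the event that $a$ is not joined to $\g$ in $\omega$. We claim that
\begin{equation}\label{mass}
\bM[\cA_0]\le L:=2W_K/h.
\end{equation}
On $\cA_0$, the cluster of $a$ formed by the odd edges of $n_1$ contains $b$, and $n_1$ vanishes on the ghost edges at this cluster. Adding one unit of $n_1$ on $b\g$ multiplies the weight by $hd_b$ and gives the sources $a\g$. The vertex $b$ can be recovered afterwards. Hence $\sum_bhd_b\,\bZ^{ab,\emptyset}[\cA_0]\le\langle\sigma_a\rangle\le1$, and \eqref{mass} follows.

\emph{The martingale.} Condition on $(a,b,\omega)$. For $e\in\cE$, put
\[
I_e:=\P(\cA\mid B_e=0)-\P(\cA\mid B_e=1),\qquad\xi_e:=K_e(1-B_e/p_e).
\]
The probability that $\cA$ occurs and $e$ joins $S$ to $\Gamma$ is $(1-p_e)I_e$. Also $\E[\xi_e\one_\cA]=K_e(1-p_e)I_e$. If $e$ does not touch a set $S_0\not\ni\g$, then the event $\{S=S_0\}$ is independent of $B_e$. Therefore
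\begin{equation}\label{russo}
\E[K(S,\Gamma)\one_\cA]=\E\Big[\one_\cA\sum_{e\in\cE\text{ touching }S}\xi_e\Big].
\end{equation}
Explore $S$ by revealing, one at a time, the variables $B_e$ of the edges of $\cE$ that touch the current cluster of $a$. The partial sums $X_k$ of the revealed $\xi_e$ form a martingale, which we keep constant after the last step $\tau$. The sum in \eqref{russo} is $X_\tau$. On $\cA$ we have $\tau\le d(S)/\eps$.

Since $\eps\le K_e\le2J_e$,
\[
\E\xi_e^2=\frac{K_e^2}{\sinh^2J_e}\le4,\qquad\E\xi_e^4\le\frac{K_e^4(1-p_e)}{p_e^3}\le\frac{16J_e^4\cosh^4J_e}{\sinh^6J_e}\le\frac C{\eps^2}.
\]
By the Burkholder--Rosenthal inequality \cite{Bur}, $\E\max_{k\le n}X_k^4\le C(n^2+n\eps^{-2})$. This is at most $Cn^2$ when $n\ge\eps^{-2}$.

\emph{Summing over scales.} Let $n_j:=2^j/(h\eps)$ for $j\ge0$, so that $n_j\ge\eps^{-2}$. Let $\mathcal B_0:=\cA\cap\{\tau\le n_0\}$, and for $j\ge1$ let $\mathcal B_j:=\cA\cap\{n_{j-1}<\tau\le n_j\}$. By \eqref{two}, \eqref{mass} and Markov's inequality, $\bM[\mathcal B_j]\le2^{1-j}L$ for all $j\ge0$. The event $\cA_0$ is determined by $(a,\omega)$, so $\bM[\one_{\cA_0}\max_{k\le n_j}X_k^4]\le CLn_j^2$. H\"older's inequality now gives
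\[
\bM[|X_\tau|\one_\cA]\le\sum_{j\ge0}(2^{1-j}L)^{3/4}(CLn_j^2)^{1/4}\le CL\sqrt{n_0}\sum_{j\ge0}2^{-j/4}.
\]
Together with \eqref{two} and \eqref{russo}, this proves the proposition.
\end{proof}

\subsection{Completing the proof of Lemma \ref{strong}}

We may assume $\delta\le\eps$, because $D_\cE(\delta)\le2W\delta$. Let $K_e$ be the original coupling of $e\in\cE$. Let $u(t,h):=\langle H_K\rangle$ when the couplings on $\cE$ are $(1+t)K_e$, with $|t|\le\frac12$, and the field is $hd_x$. For $h\le\eps$, Propositions \ref{cs}(b) and \ref{akn} and H\"older's inequality give
\[
\partial_hu\le h^{-1/2}(2W_K)^{3/4}\Big(\sum_{(x,y)}K_{xy}R(x,y)\Big)^{1/4}\le CW\eps^{-1/8}h^{-7/8}.
\]
Integrating, and using Griffiths' inequality for the lower bound, we obtain
\begin{equation}\label{inh}
0\le u(t,h)-u(t,0)\le CW(h/\eps)^{1/8}.
\end{equation}
The functions $\sigma_x+\sigma_y\pm\sigma_x\sigma_y$ are non-decreasing, and hence so are $M\pm H_K$. By FKG and Proposition~\ref{cs}(a),
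\[
\partial_tu=\Var(H_K)\le\Var(M)=\sum_yd_y\chi(y)\le2W/h.
\]
Combining this with \eqref{inh},
\[
D_\cE(\delta)\le\delta\{u(\delta,0)-u(-\delta,0)\}\le\delta\big\{4W\delta/h+CW(h/\eps)^{1/8}\big\}.
\]
The choice $h=\delta^{8/9}\eps^{1/9}\le\eps$ proves the lemma. \qed

\section{Proofs of the corollaries and of Theorem \ref{cubic}}\label{pfapps}

\subsection{Proofs of Corollaries \ref{conc}, \ref{test}, \ref{limit} and \ref{graphs}}

Let $Y:=\frac\beta2(H_N-\E_\beta H_N)$. The two numbers $\log\E_\beta e^{\pm\delta Y}$ are non-negative and add up to $\Delta_N(\beta,\delta)$. So each is at most $CN\delta^{1+\kappa}$. Taking $\delta=\frac12N^{-1/(1+\kappa)}$ gives $\E_\beta\cosh(\delta Y)\le C$, which implies Corollary~\ref{conc}(a). Part (b) is Chernoff's bound with $\delta=ct^{1/\kappa}$. For part (c), the monotonicity of $F_N'$ gives
\[
\Delta_N(\beta,2\delta)\ge\beta\delta\{F_N'(\beta+\beta\delta)-F_N'(\beta-\beta\delta)\}.
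\]

The symmetrized divergence in Corollary~\ref{test}(a) equals
\[
\beta\sum_{i<j}\big(\tilde J_N(i,j)-J_N(i,j)\big)\big(\tilde\E_\beta\sigma_i\sigma_j-\E_\beta\sigma_i\sigma_j\big).
\]
By Griffiths' inequality, both expectations lie between $\E_{\beta-\beta\delta}\sigma_i\sigma_j$ and $\E_{\beta+\beta\delta}\sigma_i\sigma_j$. The sum is therefore at most $\beta\delta\{F_N'(\beta+\beta\delta)-F_N'(\beta-\beta\delta)\}$, and Corollary~\ref{conc}(c) applies. Parts (b) and (c) follow from Pinsker's inequality and Le Cam's two-point argument.

In Corollary~\ref{limit}, the functions $F_N'/N$ are locally bounded on $I$ by convexity. By Corollary~\ref{conc}(c) they satisfy a common local H\"older bound. So they converge locally uniformly to $F'$, and Corollary~\ref{conc}(a) gives the law of large numbers.

Corollary~\ref{graphs} follows in the same way from Theorem~\ref{sparse} with $\eps=\min(\beta,1)$, with $1/9$ in place of $\kappa$. \qed

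\subsection{Proof of Theorem \ref{cubic}}

We use four known facts at $\beta_c$.
\begin{enumerate}
\item[(i)] The Gibbs state is unique for $h>0$ \cite{FV} and for $h=0$ \cite{ADS}.
\item[(ii)] For $h=0$, $\langle\sigma_0\sigma_z\rangle\le C/|z|$. This is the infrared bound \cite{FSS,MMS}.
\item[(iii)] For free zero-field models, if $z\in U\subset\Lambda$ and $v\in\Lambda\setminus U$, then
\[
\langle\sigma_z\sigma_v\rangle_\Lambda\le\beta_c\sum_{y\in U,\ x\in\Lambda\setminus U,\ x\sim y}\langle\sigma_z\sigma_y\rangle_U .
\]
This is a weak form of the Simon--Lieb inequality \cite{Lieb,DCT}.
\item[(iv)] For every $r\ge1$ there is $z$ with $|z|_\infty=r$ and $\langle\sigma_0\sigma_z\rangle_{\Lambda_r}\ge cr^{-2}$ \cite{Lieb,DCT}.
\end{enumerate}

Apply Section~\ref{pfstrong} on a large three-dimensional torus, with $\cE=E$, $J_e=K_e=\beta_c$ and $\eps=\min(\beta_c,1)$. The field is then $6\beta_ch$, and the constant factor plays no role. By symmetry, Proposition~\ref{akn} gives $R(x,y)\le Ch^{-3/2}$ for neighbors $x,y$ and $h\le\eps$.

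Take $z$ as in (iv). On the event $\{0\in\Gamma,\ z\notin\Gamma\}$, apply (iii) with $\Lambda=\Lambda_r$, $U=\Lambda_r\setminus\Gamma$ and $v=0$. By Griffiths' inequality, $\langle\sigma_z\sigma_y\rangle_U\,\chi_\Gamma(z)\le\chi_\Gamma(y)$. Hence
\[
\one\{0\in\Gamma\}\chi_\Gamma(z)\le Cr^2\sum_{x,y\in\Lambda_r,\ x\sim y}\one\{x\in\Gamma\}\chi_\Gamma(y).
\]
Taking $L^2$ norms gives $R(0,z)^{1/2}\le Cr^5h^{-3/4}$. The same argument bounds $R(z,0)$. By Proposition~\ref{cs}(b),
\[
\partial_h\langle\sigma_0\sigma_z\rangle\le Cr^{5/2}h^{-7/8}.
\]
Integrate in $h$ and let the size of the torus tend to infinity. By (i), (ii) and Griffiths' inequality, for small $h$,
\[
m(\beta_c,h)^2\le C/r+Cr^{5/2}h^{1/8}.
\]
The choice $r=\lceil h^{-1/28}\rceil$ proves the first bound. It is trivial for the other values of $h$.

On the torus, GHS implies $\langle\sigma_0;\sigma_x\sigma_y\rangle\le\langle\sigma_0;\sigma_x\rangle+\langle\sigma_0;\sigma_y\rangle$, and so $\partial_\beta m\le6\,\partial_hm$. It follows that $m^*(\beta)\le m(\beta_c,6(\beta-\beta_c))$, which is the second bound.

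For the third, let $Z^+_n(h)$ be the partition function in $\Lambda_n$ with plus boundary condition and field $h$. Its logarithm differs from $|\Lambda_n|$ times the infinite-volume pressure by at most $Cn^2$. By Griffiths' inequality and convexity,
\[
h|\Lambda_n|\langle\sigma_0\rangle^+_{\Lambda_{2n}}\le h\sum_{x\in\Lambda_n}\langle\sigma_x\rangle^+_{\Lambda_n}\le\log\frac{Z_n^+(h)}{Z_n^+(0)}\le h|\Lambda_n|\,m(\beta_c,h)+Cn^2.
\]
Taking $h=n^{-56/57}$ completes the proof. \qed

\appendix
\section{Proofs of technical lemmas}\label{app}

\subsection{Proof of Lemma \ref{weak}}

We replace the edges of $\cE$ by their mean field, and keep all other edges as they are. Mean-field approximations for weak couplings are familiar from \cite{BaM}, and the use of GHS concavity to control a fixed point is familiar from \cite{DM}.

Let $K$ be the symmetric matrix of the couplings on $\cE$, and let $h:=\eps^{1/2}$. Let $\pi$ be the model with the edges of $\cE$ removed and the uniform field $h$ added. For $s\in[\frac12,\frac32]$, put
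\[
f(s):=\log\E_\pi e^{s\sigma'K\sigma/2}.
\]
Up to an additive constant, $|f(s)-f_\cE(s-1)|\le Nh$. Define
\[
I(\mu):=\min\{D(\nu\|\pi):\E_\nu\sigma=\mu\},\qquad\Phi(s):=\max_{\mu\in[0,1]^N}\Big\{\frac s2\mu'K\mu-I(\mu)\Big\}.
\]
Let $m(g)$ and $A(g)$ be the mean vector and covariance matrix of $\sigma$ when the edges of $\cE$ are removed and the total field is $g\in\mathbb R^N$. Inequalities between vectors are coordinatewise.

\emph{Maximizers.} The function $I$ is smooth in $(-1,1)^N$ and has infinite slope at the boundary. So a maximizer $\mu$ lies in $[0,1)^N$. It equals $m(g)$ for $g:=h\one+\nabla I(\mu)$. Optimality gives $g\ge h\one+sK\mu$, with equality in the coordinates where $\mu_x>0$. By Griffiths' inequality $\mu_x\ge\tanh g_x>0$ for all $x$. Hence
\begin{equation}\label{fixed}
\mu=m(g),\qquad g=h\one+sK\mu.
\end{equation}

\emph{Approximation.} The Gibbs variational principle states that $f(s)=\max_\nu\{\frac s2\E_\nu\sigma'K\sigma-D(\nu\|\pi)\}$. First take for $\nu$ the model with the field $g$ of \eqref{fixed}. It has $D(\nu\|\pi)=I(\mu)$ and non-negative covariances, so $f(s)\ge\Phi(s)$. Next, the maximizing $\nu$ is a ferromagnet in the uniform field $h$. Its mean is non-negative. By GHS, its covariances are non-negative with row sums at most $1/h$. As the entries of $K$ are at most $\eps$, we conclude that
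\begin{equation}\label{approx}
0\le f(s)-\Phi(s)\le N\eps/h=N\eps^{1/2}.
\end{equation}

\emph{Strict concavity.} For $g\ge0$, we claim that
\begin{equation}\label{concave}
m(g)\ge A(g)\big(g+\tfrac23g^2\tanh g\big),
\end{equation}
where functions of $g$ act coordinatewise. Let $\phi(t):=m_x(tg)$ for $0\le t\le1$. All third cumulants are non-positive by GHS, and $\langle\sigma_x;\sigma_z;\sigma_z\rangle=-2m_zA_{xz}$. Keeping only these terms,
\[
-\phi''(t)\ge2\sum_zm_z(tg)A_{xz}(tg)g_z^2\ge2t\sum_zA_{xz}(g)g_z^2\tanh g_z.
\]
Here we used $m_z(tg)\ge\tanh(tg_z)\ge t\tanh g_z$, and $A(tg)\ge A(g)$ entrywise by GHS. Since $\phi(0)=0$, we have $\phi(1)-\phi'(1)=-\int_0^1t\phi''(t)\,dt$, and \eqref{concave} follows. By considering separately $v\le h^{1/3}$ and $v\ge h^{1/3}$, we also have
\begin{equation}\label{elem}
h+\tfrac23v^2\tanh v\ge\tfrac12h^{2/3}v\qquad(v\ge0).
\end{equation}

\emph{Comparison of maximizers.} Let $\mu$ and $\tilde\mu$ be maximizers at $s$ and $s(1+\rho)$, where $\rho>0$. We show that
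\begin{equation}\label{compare}
\mu\ge(1-2\rho h^{-2/3})\tilde\mu.
\end{equation}
Let $1+\eta:=\max_x\tilde\mu_x/\mu_x$, attained at $x$. We may assume $\eta>0$. Let $g$ be as in \eqref{fixed}. The field associated with $\tilde\mu$ is at most
\[
\tilde g:=g+\{\eta+(1+\eta)\rho\}(g-h\one).
\]
By GHS, $m$ is concave along non-negative directions. So $\eta\mu_x=\tilde\mu_x-\mu_x\le[A(g)(\tilde g-g)]_x$. Comparing with \eqref{concave}, we get
\[
\eta\big[A(g)\big(h\one+\tfrac23g^2\tanh g\big)\big]_x\le(1+\eta)\rho\,[A(g)g]_x.
\]
The entries of $A(g)$ are non-negative and $[A(g)g]_x>0$. Thus \eqref{elem} gives $\eta/(1+\eta)\le2\rho h^{-2/3}$, which is \eqref{compare}.

\emph{Conclusion.} Put $\delta_1:=\eps^{5/12}$. Let $\mu$ and $\tilde\mu$ be maximizers at $1-\delta_1$ and $1+\delta_1$, so that $\rho\le4\delta_1$. Use each of them as a trial point for $\Phi(1)$. Since $\tilde\mu'K\tilde\mu\le2W$, \eqref{compare} gives
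\[
\Phi(1+\delta_1)+\Phi(1-\delta_1)-2\Phi(1)\le\frac{\delta_1}2\big(\tilde\mu'K\tilde\mu-\mu'K\mu\big)\le CW\delta_1^2h^{-2/3}=CW\eps^{1/2}.
\]
With \eqref{approx}, this shows that $D_\cE(\delta_1)\le C(N+W)\eps^{1/2}$. The lemma follows because $D_\cE(\delta)/\delta\le D_\cE(\delta_1)/\delta_1$. \qed

\subsection{Proof of Lemma \ref{contract}}

We contract highly connected sets, as is done in cut sparsification \cite{BK}. Let $\cut(\sigma)$ be the total coupling of the edges with $\sigma_e=-1$. The function
\[
\varphi(t):=\log\sum_\sigma e^{-2(1+t)\cut(\sigma)}
\]
differs from $f_E(t)$ by an affine function. Call a set $U\subset V$ \emph{heavy} if $|U|\ge2$ and the edges inside $U$ have total coupling at least $\lambda(|U|-1)$.

Let $U$ be a heavy set that is minimal under inclusion. For every partition of $U$ into $r\ge2$ parts $U_i$, the edges between different parts have total coupling at least
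\[
\lambda(|U|-1)-\sum_i\lambda(|U_i|-1)=\lambda(r-1).
\]
By the fractional form of the Tutte--Nash-Williams theorem \cite[Chapters 50--51]{Schr}, this condition implies that there is a random spanning tree $T$ of $U$ with $\lambda\P(e\in T)\le J_e$ for all $e$. Let $\cut_U$ count only the edges inside $U$. For $t\ge-\frac12$, Jensen's inequality gives
\[
\sum_{\sigma\in\{-1,1\}^U}e^{-2(1+t)\cut_U(\sigma)}\le\E\sum_{\sigma\in\{-1,1\}^U}e^{-\lambda|\{e\in T:\,\sigma_e=-1\}|}=2(1+e^{-\lambda})^{|U|-1}.
\]
So in the model on $U$ alone, all spins agree with probability at least $\exp\{-(|U|-1)e^{-\lambda}\}$. The indicator of this event is a non-negative combination of the functions $\sigma_A$. By Griffiths' inequality, the same bound holds in the full model.

Now contract $U$ to one vertex, adding the couplings of parallel edges and discarding loops. This restricts the sum defining $\varphi$ to the configurations that are constant on $U$. It therefore lowers $\varphi(t)$ by an amount in $[0,(|U|-1)e^{-\lambda}]$, and it removes $|U|-1$ vertices. Repeat until no heavy set remains. The final ferromagnet has total coupling at most $\lambda N$. Its function $\tilde\varphi$ satisfies $0\le\varphi(t)-\tilde\varphi(t)\le Ne^{-\lambda}$ for all $t\ge-\frac12$, which proves the lemma. \qed

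\end{document}
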